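\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{problem}[theor]{Problem}
\newtheorem{definition}[theor]{Definition}
\newtheorem{remark}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\smin}{s_{\min}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Obstructions to subspace injectivity are local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An oblivious subspace injection is an isotropic random $n\times k$ matrix $S$ such that $S^\top$ is likely to be bounded below on any fixed $r$-dimensional subspace. Huang, Rudelson and Tikhomirov showed that a small group of nearly dependent rows can destroy this property. We prove a converse for all sketches with i.i.d.\ centered isotropic rows of unit length. Suppose that every $O(\log r)$ out of $O(r\log^3r)$ sampled rows have smallest singular value at least $a$. Then the smallest singular value on every fixed subspace is at least $a-\sqrt{r/k}$, up to an arbitrarily small error. No bound on the largest singular value is needed. The same principle characterizes the deterministic matrices whose random column subsets are well invertible in the Bourgain--Tzafriri regime.

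As a consequence, we find the limiting injectivity of sparse sketches with $\zeta$ nonzero entries per row, at every aspect ratio $r/k\to y\in(0,1)$. It equals the Gaussian value $(1-\sqrt y)^2$ as soon as $\zeta\gg\sqrt{\log r}$, and it is zero for $\zeta\ll\sqrt{\log r}$. Below the threshold, and in particular at constant sparsity, the worst subspace loses $r e^{-\Theta(\zeta^2)}$ dimensions, and the rest is injected almost as well as by a Gaussian matrix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: the injectivity of a sketch}

A sketching algorithm compresses its input by applying $S^\top$, where $S$ is a random $n\times k$ matrix. Cama\~no, Epperly, Meyer and Tropp \cite{CEMT} showed that, for least squares and low-rank approximation, a one-sided guarantee on $S$ is enough. We call a matrix with orthonormal columns an \emph{isometry}, and write $\smin(A)=\min_{|x|=1}|Ax|$.

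\begin{definition}[Oblivious subspace injection; see \cite{CEMT,HRT}]
A random $n\times k$ matrix $S$ is an \emph{$(r,\alpha)$-OSI} if $\Exp SS^\top=I_n$ and, for each fixed $n\times r$ isometry $U$, we have $\smin(S^\top U)^2\ge\alpha$ with probability at least $9/10$. The \emph{injectivity} $\alpha_r(S)$ is the largest such $\alpha\ge0$.
\end{definition}

The error bounds of \cite{CEMT} deteriorate as $\alpha$ decreases. The benchmark is the Gaussian sketch, whose injectivity tends to $(1-\sqrt y)^2$ when $r/k\to y\in(0,1)$ \cite{BY}. Sparse sketches are much cheaper to apply.

\begin{definition}[Sparse sketches]\label{def:sparse}
A \emph{$\zeta$-sparse sketch} has i.i.d.\ rows. Each row has a random support of size $\zeta$, filled with independent symmetric values $\pm\zeta^{-1/2}$. We allow two laws for the support. In the \emph{SparseStack} model, $[k]$ is split into $\zeta$ equal blocks and one uniform position is drawn independently from each. In the \emph{combinatorial} model, the support is a uniform $\zeta$-subset of $[k]$.
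\end{definition}

Guided by experiments with $k=2r$ and $\zeta=4$, the authors of \cite{CEMT} conjectured that SparseStack is an $(r,1/2)$-OSI with $k=O(r)$ and $\zeta=O(1)$. Huang, Rudelson and Tikhomirov \cite{HRT} disproved this by finding small tree-shaped groups of nearly dependent rows.

In the positive direction, Tropp \cite{Tropp26} obtained injectivity $1-\varepsilon$ with $k=O(r/\varepsilon^2)$ and $\zeta=O(\varepsilon^{-1}\log r)$, and Heidary \cite{Heidary} proved the two-sided version conjectured by Nelson and Nguyen. Dimension $k=(1+\theta)r$ was reached in \cite{CDDR} with $\zeta=O_\theta(\log^4r)$. Most recently, Beretta, Bombari, Glasgow, Meyer, Shin and Woodruff \cite{Beretta} showed that sparsity of order $\sqrt{\log r}$ gives some constant injectivity once $k/r$ is a large enough constant. They also showed that, under an overlap condition, sparsity $\Omega(\sqrt{\log r/\log\log r})$ is necessary. The following questions remained.

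\begin{problem}\label{prob:main}
Are small groups of nearly dependent rows the only reason for a sketch to lose injectivity? Can a sketch with $\zeta=o(\log r)$ match the Gaussian benchmark? How much of a subspace is lost at constant sparsity?
\end{problem}

\subsection{Local obstructions}

A \emph{$(q,a)$-obstruction} is a family of at most $q$ vectors such that the matrix having them as columns satisfies $\smin<a$. We write $t_+=\max(t,0)$.

\begin{theor}[Main result: obstructions to injectivity are local]\label{thm:main}
For every $\varepsilon\in(0,1)$ there is $C=C(\varepsilon)$ with the following property. Let $n,k\ge r\ge C$ and $a\in(0,1]$. Let the rows of the $n\times k$ matrix $S$ be independent copies of a vector $Y$ with
\[
|Y|=1,\qquad \Exp Y=0,\qquad \Exp YY^\top=I_k/k .
\]
Let $\pi_{\rm loc}$ be the probability that $\lceil Cr\log^3r\rceil$ independent copies of $Y$ contain a $(C\log r,a)$-obstruction. Then for every $n\times r$ isometry $U$,
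\[
\Prob\Big\{\smin(S^\top U)^2\le\big(a-\sqrt{r/k}\big)_+^2-\varepsilon\Big\}\le C\pi_{\rm loc}+\frac1r .
\]
\end{theor}

Thus a single local test certifies injectivity on all subspaces, whatever the ambient dimension. An obstruction among $r$ rows spoils a coordinate subspace, so the test is necessary up to the factor $C\log^3r$ in the number of sampled rows. The loss $\sqrt{r/k}$ already occurs for rows uniform on the sphere.

The hypothesis and the conclusion both concern only the lower end of the spectrum. This is essential for sparse sketches: when $\zeta=o(\log r)$ and $k=O(r)$, the norm of $S^\top U$ can be unbounded (see \cite{Beretta}). Two-sided tools such as \cite{BvH,Heidary} then give no lower bound. The one-sided bounds of \cite{KM,Oliveira} require $S^\top U$ to have independent rows with small-ball or moment conditions, which is a different setting.

The same principle applies to a deterministic $k\times n$ matrix $M$ with unit columns. The restricted invertibility theorem \cite{BT,SS} provides one well-invertible set of $cn/\|M\|^2$ columns, and \cite{HRT} shows that for sparse $M$ such sets are rare. Known sufficient conditions for a random set to be well invertible \cite{Tropp08,CD} require small coherence and control both ends of the spectrum. Let $\Omega(p)\subset[n]$ contain each index independently with probability $p$, and let $M_\Omega$ be the column submatrix indexed by $\Omega$ (with $\smin(M_\emptyset)=1$).

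\begin{theor}[Random column subsets of an arbitrary matrix]\label{thm:subsets}
Let $M$ be a $k\times n$ matrix with unit columns. Let $\varepsilon\in(0,1)$, $L=\lceil14/\varepsilon\rceil$, $0<p\le1/L$ and $a\in(0,1]$, and let $q\ge1$ be an integer. Let $\pi_{\rm loc}$ be the probability that the columns indexed by $\Omega(Lp)$ contain a $(q+1,a)$-obstruction. Then
\[
\Prob\Big\{\smin(M_{\Omega(p)})^2\le\big(a-\sqrt p\,\|M\|\big)_+^2-\varepsilon\Big\}
\le\frac{384}{\varepsilon^2}\,\pi_{\rm loc}+3n\,e^{-\varepsilon^2q/288}.
\]
\end{theor}

\begin{cor}[When well-invertible subsets are typical, and when they are rare]\label{cor:char}
Let $M^{(k)}$ be $k\times n_k$ matrices with unit columns, $n_k\ge k$ and $\|M^{(k)}\|^2=O(n_k/k)$. Let $q_k/\log n_k\to\infty$. For $\theta\in(0,1)$, let $M^{(k)}_\theta$ consist of $\lfloor\theta k\rfloor$ uniformly chosen columns.
\begin{enumerate}
\item There are $\theta,\alpha>0$ with $\smin(M^{(k)}_\theta)\ge\alpha$ with probability $1-o(1)$ if and only if there are $\theta,a>0$ such that $M^{(k)}_\theta$ contains no $(q_k,a)$-obstruction with probability $1-o(1)$.
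\item We have $\smin(M^{(k)}_\theta)\to0$ in probability for every $\theta$ if and only if, for all $\theta,a>0$, the matrix $M^{(k)}_\theta$ contains a $(q_k,a)$-obstruction with probability $1-o(1)$.
\end{enumerate}
\end{cor}

Part (2) is a converse to \cite{HRT} with no sparsity or overlap assumption: whenever well-invertible subsets are rare, small obstructions are responsible. The logarithmic size cannot be lowered (Remark~\ref{rem:simplex}).

\subsection{Sparse sketches}

Let $s_{(K)}(A)$ be the $K$-th smallest singular value of $A$, so that $s_{(1)}=\smin$. Put $\zeta_*=\min\{\zeta,e^{\sqrt{\log r}}\}$.

\begin{theor}[The lower spectrum of a sparse sketch]\label{thm:sparse}
For every $\varepsilon\in(0,1)$ there is $C=C(\varepsilon)$ with the following property. Let $n,k\ge r\ge C$, let $S$ be a $\zeta$-sparse $n\times k$ sketch, and let $U$ be an $n\times r$ isometry. Then for $K\in[r]$ and $\beta\in[1/r,1/2]$, with probability at least $1-\beta$,
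\[
s_{(K)}(S^\top U)^2\ \ge\ \Big(1-\sqrt{\frac rk}\,\Big)^2-\varepsilon\sqrt{\frac rk}-\frac{C}{\zeta_*}\sqrt{\log\frac{r}{K\beta}} .
\]
\end{theor}

With $K=1$ and $r$ large, this gives:
\begin{itemize}
\item an $(r,1/2)$-OSI with $k\ge12r$ and $\zeta=O(\sqrt{\log r})$, which is the conjecture of \cite{CEMT} with the corrected sparsity;
\item constant injectivity with $k=(1+\theta)r$ and $\zeta=O_\theta(\sqrt{\log r})$, for every $\theta>0$;
\item injectivity $1-\varepsilon$ with $k=O(r/\varepsilon^2)$ and $\zeta=O(\varepsilon^{-1}\sqrt{\log r})$, uniformly in $\varepsilon\ge e^{-\sqrt{\log r}/2}$.
\end{itemize}
Other values of $K$ describe sparser sketches. For every $\zeta$, with probability at least $9/10$, at most
\[
10\,r\,e^{-c(\varepsilon)\zeta^2}
\]
squared singular values of $S^\top U$ lie below $(1-\sqrt{r/k})^2-\varepsilon$. A count of the trees of \cite{HRT} shows that the exponent $\zeta^2$ is correct.

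\begin{prop}[Sharpness]\label{prop:sharp}
For $D\ge1$ and $\alpha\in(0,1)$ there is $C=C(D,\alpha)$ with the following property. Let $S$ be a $\zeta$-sparse sketch with $r\le k\le Dr$ and $C\zeta^2\le\log r$, and let $U$ consist of the first $r$ coordinate vectors. With probability at least $1-4/\sqrt r$, at least $re^{-C\zeta^2}$ squared singular values of $S^\top U$ are at most $\alpha$.
\end{prop}

\begin{cor}[Limiting injectivity]\label{cor:limit}
For $\zeta$-sparse sketches with $r\to\infty$, $r/k\to y\in(0,1)$ and arbitrary $n\ge r$,
\[
\alpha_r(S)\longrightarrow
\begin{cases}
(1-\sqrt y)^2&\text{if }\zeta/\sqrt{\log r}\to\infty,\\
0&\text{if }\zeta/\sqrt{\log r}\to0.
\end{cases}
\]
\end{cor}

In particular, the critical exponent asked for at the end of \cite{HRT} equals $1/2$ in both models; for SparseStack this exponent was found in \cite{Beretta}. We do not determine the limit when $\zeta/\sqrt{\log r}$ tends to a positive constant.

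\subsection{Technical overview}

Let $Y_1,\dots,Y_n$ be the columns of $S^\top$ and put $A=S^\top U$. We have to bound the top eigenvalues of $X=I-A^\top A$. Powers of $X$ are useless for this, since they are dominated by its large negative eigenvalues.

\subsubsection{A one-sided test function}
We test $X$ against $\Phi$, the square root of a Gibbs state proportional to $e^{tX}$. This is not a polynomial in the columns. However, an exchangeable pair argument in the style of \cite{MJCFT} shows that its total influence is $O(\log r)$, however large $\|X\|$ is. So a typical term of its Efron--Stein expansion involves only $O(\log r)$ columns.

\subsubsection{A mean part and a local part}
We split $A\Phi$ in two. The mean part has relative size $\sqrt{r/k}$; this extends to general columns the ``$d+\ell-1$'' estimate in Heidary's operator model \cite{Heidary}. The square of the other part is computed by a discrete form of the Skorokhod isometry \cite{Nualart}. It is a sum of quadratic forms in the Gram matrices of small sets of columns.

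\subsubsection{Two-stage sampling}
An Efron--Stein component can concentrate on very unlikely values of its columns, so these Gram matrices need not be typical. As in \cite{HRT}, we first expose a larger sample, and we take the expansion conditionally on it. The cross terms change only by an explicit scalar factor, and now only Gram matrices present in the larger sample appear. Columns of small leverage are treated separately; a split by leverage is also used in \cite{Tikhomirov}.

\subsubsection{Trees}
In a sparse sketch, $q=O(\log r)$ columns span a graph that is almost a forest. A forest on $q$ vertices has spectral radius $O(\sqrt q)$, and each edge has weight $1/\zeta$. This is the origin of the term $\sqrt{\log r}/\zeta$.

\subsection{Organization}
Section~\ref{sec:test} states a general inequality and reduces it to an estimate for test functions, which is proved in Section~\ref{sec:local}. Section~\ref{sec:proofs} deduces Theorems~\ref{thm:main} and~\ref{thm:subsets}. Section~\ref{sec:sparse} treats sparse sketches, and Section~\ref{sec:open} lists open problems.

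\section{From spectra to test functions}\label{sec:test}

We write $|\cdot|$ and $\ip\cdot\cdot$ for the Euclidean or Hilbert--Schmidt norm and inner product, and $\|\cdot\|$ for the operator norm. The \emph{hollow Gram matrix} of a family of vectors is its Gram matrix with the diagonal set to zero.

\subsection{The general inequality}

The following setting is kept throughout Sections~\ref{sec:test} and~\ref{sec:local}. Let $Y_1,\dots,Y_n$ be independent centered random vectors in $\R^k$ with $|Y_j|\le1$. Let $H$ be their hollow Gram matrix, and $H_T$ its principal submatrix indexed by $T$. Let $U$ be an $n\times r$ isometry with rows $u_j^\top$, and put
\[
A=\sum_jY_ju_j^\top,\qquad X=-U^\top HU=-\sum_{i\ne j}\ip{Y_i}{Y_j}\,u_iu_j^\top .
\]
For unit vectors $Y_j$ we have $A^\top A=I-X$. Put $\Sigma_j=\Exp Y_jY_j^\top$, and fix numbers with $0<\sqrt\tau\le\sigma\le a\le1$ such that
\[
\max_j\|\Sigma_j\|\le\tau,\qquad\Big\|\sum_j|u_j|^2\Sigma_j\Big\|\le\sigma^2 .
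\]
Set $\delta=1-a^2$. Fix integers $L\ge2$, $q\ge1$ and a number $\ell\in(0,1]$, and let
\[
J=\{j:|u_j|^2\ge\ell\},\qquad\text{so that }|J|\le r/\ell .
\]

\begin{definition}[The obstruction event]\label{def:bad}
For each $j\in J$ take $L$ copies $Y_j^1,\dots,Y_j^L$ of $Y_j$, all copies being independent. Let $\Bad$ be the event that, for some $T\subset J$ with $|T|\le q+1$ and some choice of one copy for each $j\in T$, the hollow Gram matrix of the chosen vectors has an eigenvalue smaller than $-\delta$.
\end{definition}

Finally, fix $\lambda$ and define $\xi$ by
\begin{equation}\label{eq:params}
\lambda\ge1-(a-\sigma)^2+\tau+\frac{6\delta}L,\qquad
\xi=\frac{4\lambda}q+10\big(\sqrt\tau+\ell^{1/3}\big).
\end{equation}
In the special case $U=I_n$, where $J=[n]$, we define instead $\xi=4\lambda/q$. Note that $\lambda\ge\delta$.

\begin{theor}[One-sided local-to-global inequality]\label{thm:general}
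For $\eta\in(0,1/2]$ and $K\in[r]$,
\[
\Prob\big\{X\text{ has at least $K$ eigenvalues}\ge(1+4\eta)\lambda\big\}
\le\frac{16\,\Prob(\Bad)}{\eta\lambda}+\frac{3r}K\exp\Big(-\frac{2\eta^2\lambda}{\xi}\Big).
\]
\end{theor}

\subsection{Influences}

Let $\Exp_j$ denote integration in $Y_j$, and let $\Delta_j=I-\Exp_j$. These are commuting orthogonal projections on vector-valued $L_2$ functions of $(Y_1,\dots,Y_n)$. The Efron--Stein decomposition \cite{ES} is the orthogonal expansion
\[
f=\sum_{T\subset[n]}f_T,\qquad f_T=\prod_{j\in T}\Delta_j\prod_{j\notin T}\Exp_j\,f .
\]
We say that $f$ is \emph{homogeneous of degree $d$} if only sets of size $d$ occur. The \emph{total influence} of $f$ is
\[
\Inf(f)=\sum_j\Exp|\Delta_jf|^2=\sum_T|T|\,\Exp|f_T|^2 .
\]

\begin{prop}[Test function estimate]\label{prop:key}
Let $\Phi$ be a Borel function of $(Y_1,\dots,Y_n)$ with values in $r\times r$ matrices and with $|\Phi|\le1$ everywhere. Then
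\[
\Exp\ip\Phi{X\Phi}\le\lambda\,\Exp|\Phi|^2+\xi\Inf(\Phi)+4\,\Prob(\Bad).
\]
\end{prop}

We prove this in Section~\ref{sec:local}. The next lemma supplies the test function.

\begin{lemma}[Gibbs states have small influence]\label{lem:gibbs}
For $t,K>0$ and $\lambda_*\in\R$, put
\[
Z=K+\tr e^{t(X-\lambda_*)},\qquad\rho=e^{t(X-\lambda_*)}/Z,\qquad\Phi=\rho^{1/2}.
\]
Then $\Inf(\Phi)\le\frac t2\,\Exp\tr(X\rho)$.
\end{lemma}

\begin{proof}
For $x,y>0$, Cauchy--Schwarz applied to $\int_y^x\frac{ds}{2\sqrt s}$ gives
\[
(\sqrt x-\sqrt y)^2\le\tfrac14(x-y)(\log x-\log y).
\]
Let $P,P'$ be positive definite matrices. Apply this inequality to each pair of their eigenvalues, multiply by the squared inner product of the corresponding eigenvectors, and sum. The result is
\[
|P^{1/2}-P'^{1/2}|^2\le\tfrac14\tr\big[(P-P')(\log P-\log P')\big].
\]

Fix $j$, and let primes denote the objects obtained by resampling $Y_j$. Take $P=\rho\oplus(K/Z)$ and $P'=\rho'\oplus(K/Z')$. Both have trace one, and $\log P-\log P'$ differs from $t(X-X')\oplus0$ by a multiple of the identity. Hence
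\[
|\Phi-\Phi'|^2\le\tfrac t4\tr[(\rho-\rho')(X-X')].
\]
By exchangeability,
\[
\Exp|\Delta_j\Phi|^2=\tfrac12\Exp|\Phi-\Phi'|^2\le\tfrac t4\Exp\tr[\rho(X-X')]=\tfrac t4\Exp\tr[\rho\,\Delta_jX].
\]
Since the $Y_j$ are centered, $X$ is homogeneous of degree two, so $\sum_j\Delta_jX=2X$. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Use Lemma~\ref{lem:gibbs} with $t=2\eta/\xi$ and $\lambda_*=(1+4\eta)\lambda$. Put $E=\Exp\tr(X\rho)$ and $\mu=\Exp\tr\rho$. We have $|\Phi|^2=\tr\rho\le1$, so Proposition~\ref{prop:key} gives $E\le\lambda\mu+\eta E+4\Prob(\Bad)$. Therefore
\[
E\le(1+2\eta)\lambda\mu+8\Prob(\Bad).
\]
Put $s=\eta\lambda$. Since $ye^{ty}\ge-1/(et)$ for all real $y$, every eigenvalue $x$ of $X$ satisfies
\[
xe^{t(x-\lambda_*)}\ge(\lambda_*-s)e^{t(x-\lambda_*)}-\frac{e^{-ts}}{et}.
\]
Summing over the eigenvalues and using $Z\ge K$, we get $E\ge(1+3\eta)\lambda\mu-re^{-ts}/(eKt)$. The two bounds on $E$ yield
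\[
\mu\le\frac{8\Prob(\Bad)}{\eta\lambda}+\frac rK\cdot\frac{e^{-ts}}{e\,ts},\qquad ts=\frac{2\eta^2\lambda}\xi .
\]
If $X$ has $K$ eigenvalues that are at least $\lambda_*$, then $\tr\rho\ge1/2$. So this event has probability at most $2\mu$, which proves the theorem when $ts\ge1$. When $ts<1$, the claimed bound exceeds $1$.
\end{proof}

\section{Localization and sampling}\label{sec:local}

Fix $\Phi$ as in Proposition~\ref{prop:key}, and write $\mu=\Exp|\Phi|^2$ and $\mathcal I=\Inf(\Phi)$. Define the row vectors $\psi_j=u_j^\top\Phi$. Then $\sum_j|\psi_j|^2=|\Phi|^2$ and $A\Phi=\sum_jY_j\psi_j$. Put
\[
W=\sum_j\Exp_j(Y_j\psi_j),\qquad
\mathcal D=\sum_j\Exp|Y_j|^2|\psi_j|^2\le\mu,\qquad
Q=\sum_{i\ne j}\Exp\big[H_{ij}\ip{\Delta_j\psi_i}{\Delta_i\psi_j}\big].
\]
Expanding the square gives
\begin{equation}\label{eq:energy}
\Exp\ip\Phi{X\Phi}=\mathcal D-\Exp|A\Phi|^2 .
\end{equation}

For a scalar function $f$ and a unit vector $v\in\R^k$, we have
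\[
\Exp_j[\ip v{Y_j}f]=\Exp_j[\ip v{Y_j}\Delta_jf]\le(\tau\,\Exp_j|\Delta_jf|^2)^{1/2}.
\]
Taking the supremum over $v$ and summing over coordinates, we obtain, for any row-vector-valued $f$,
\begin{equation}\label{eq:bessel}
\Exp|\Exp_j(Y_jf)|^2\le\tau\,\Exp|\Delta_jf|^2\le\tau\,\Exp|f|^2 .
\end{equation}

\subsection{Removing the mean part}

\begin{lemma}[The centered part]\label{lem:skorokhod}
We have $\Exp|A\Phi-W|^2\ge\mathcal D-\tau\mu+Q$.
\end{lemma}

\begin{proof}
Expand the square of $A\Phi-W=\sum_j\Delta_j(Y_j\psi_j)$. By \eqref{eq:bessel}, the diagonal terms sum to
\[
\mathcal D-\sum_j\Exp|\Exp_j(Y_j\psi_j)|^2\ge\mathcal D-\tau\mu .
\]
For $i\ne j$, the operators $\Delta_i,\Delta_j$ are self-adjoint and commute, so
\[
\Exp\ip{\Delta_i(Y_i\psi_i)}{\Delta_j(Y_j\psi_j)}
=\Exp\ip{\Delta_j(Y_i\psi_i)}{\Delta_i(Y_j\psi_j)}
=\Exp\ip{Y_i\Delta_j\psi_i}{Y_j\Delta_i\psi_j}.
\]
These terms sum to $Q$.
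\end{proof}

\begin{lemma}[The mean part]\label{lem:mean}
We have $\Exp|W|^2\le\sigma^2\mu+\tau\mathcal I$. If $U=I_n$, then $\Exp|W|^2\le\sigma^2\mu$.
\end{lemma}

\begin{proof}
We may treat the columns of $\Phi$ separately. So consider the operator $Bf=\sum_j\Exp_j(Y_ju_j^\top f)$ from $\R^r$-valued to $\R^k$-valued functions. Its adjoint is $B^*z=\sum_ju_j\ip{Y_j}{\Exp_jz}$. In the expansion of $\Exp|B^*z|^2$, Jensen's inequality bounds the diagonal terms by
\[
\sum_j|u_j|^2\,\Exp\ip{\Exp_jz}{\Sigma_j\Exp_jz}\le\sum_j|u_j|^2\,\Exp\ip z{\Sigma_jz}\le\sigma^2\,\Exp|z|^2 .
\]

For the other terms, introduce the $k\times k$ matrices $w_j=\Exp_j(zY_j^\top)$. Fix $i\ne j$ and coordinates $h,h'\in[k]$. The factor $(Y_j)_{h'}\Exp_iz_h$ does not depend on $Y_i$, and the factor $(Y_i)_h\Exp_jz_{h'}$ does not depend on $Y_j$. Integrating their product in $Y_i,Y_j$ and summing over $h,h'$ gives
\[
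\Exp\big[\ip{Y_i}{\Exp_iz}\ip{Y_j}{\Exp_jz}\big]=\Exp\ip{\Exp_iw_j}{\Exp_jw_i^\top}=\Exp\ip{w_j}{w_i^\top}.
\]
The last step uses $\Exp_jw_j=w_j$ and $\Exp_iw_i=w_i$. Let $\kappa$ be the operator norm of $UU^\top$ with its diagonal removed. This matrix is a difference of two positive semidefinite contractions, so $\kappa\le1$; also $\kappa=0$ if $U=I_n$. By \eqref{eq:bessel},
\[
\sum_{i\ne j}\ip{u_i}{u_j}\,\Exp\ip{w_j}{w_i^\top}\le\kappa\sum_j\Exp|w_j|^2\le\kappa\tau\Inf(z).
\]
Thus $\Exp|B^*z|^2\le\sigma^2\Exp|z|^2+\kappa\tau\Inf(z)$.

Because the $Y_j$ are centered, $B$ annihilates constants and maps homogeneous functions of degree $d$ to homogeneous functions of degree $d-1$. By duality, the squared norm of $B$ on degree $d$ is at most $\sigma^2+\kappa\tau d$. Different degrees have orthogonal images, so $\Exp|Bf|^2\le\sigma^2\Exp|f|^2+\kappa\tau\Inf(f)$.
\end{proof}

\subsection{Two-stage exposure}

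\begin{lemma}[The cross terms are local]\label{lem:cross}
We have
\[
-Q\le\Big(1+\frac6L\Big)\delta\mu+\Big(\frac{4\delta}q+6\sqrt\tau+10\ell^{1/3}\Big)\mathcal I+4\,\Prob(\Bad).
\]
If $J=[n]$, the terms $6\sqrt\tau+10\ell^{1/3}$ can be omitted.
\end{lemma}

\begin{proof}
\emph{Step 1: condition on a larger sample.}
For $j\in J$, realize $Y_j$ as $Y_j^{\iota_j}$, where the $Y_j^l$ are the copies from Definition~\ref{def:bad} and the $\iota_j$ are independent and uniform on $[L]$. Let $\mathcal F$ be the $\sigma$-field generated by all the copies, so that $\Bad\in\mathcal F$.

Given $\mathcal F$, we have a product space whose $j$-th coordinate is $\iota_j$ for $j\in J$ and $Y_j$ for $j\notin J$. Let $\Exp'_j$, $\Delta'_j$ and $f'_T$ denote its averaging operators, difference operators and Efron--Stein components. Since $\Exp_j\Phi$ does not depend on $Y_j$, we have $\Delta_j'\Phi=\Delta_j'\Delta_j\Phi$. Hence
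\begin{equation}\label{eq:condinf}
\sum_T|T|\,\Exp|\Phi'_T|^2=\sum_j\Exp|\Delta'_j\Phi|^2\le\mathcal I .
\end{equation}

Put $c_j=1-1/L$ for $j\in J$ and $c_j=1$ otherwise. For $j\in J$ and a function $f$ of $Y=(Y_1,\dots,Y_n)$,
\[
\Delta'_jf=\frac1L\sum_{l\ne\iota_j}\big(f(Y)-f(Y\text{ with $Y_j$ replaced by }Y_j^l)\big).
\]
Given $Y$ and $\iota$, the unused copies are independent and have their original laws. So for $i\ne j$, the vectors $\Delta'_j\psi_i$ and $\Delta'_i\psi_j$ are conditionally independent, with conditional means $c_j\Delta_j\psi_i$ and $c_i\Delta_i\psi_j$. Setting $\chi_j=\psi_j/c_j$, we obtain
\[
Q=\sum_{i\ne j}\Exp\big[H_{ij}\ip{\Delta'_j\chi_i}{\Delta'_i\chi_j}\big].
\]

\emph{Step 2: expand over sets of columns.}
For $j\in T\subset[n]$, put
\[
\phi_j^T=(\chi_j)'_T+(\chi_j)'_{T\setminus\{j\}},\qquad
Q_T=\sum_{\substack{i,j\in T\\ i\ne j}}H_{ij}\ip{\phi_i^T}{\phi_j^T},\qquad
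w_T=\sum_{j\in T}|\phi_j^T|^2 .
\]
For $i\ne j$ we have $\Delta'_j\chi_i=\sum_{T\ni i,j}\phi_i^T$. If two different sets $T,T'$ contain $i$ and $j$, then some index $l\ne i,j$ lies in exactly one of them. Integrating in the $l$-th coordinate annihilates $H_{ij}\ip{\phi_i^T}{\phi_j^{T'}}$. Therefore
\[
Q=\sum_T\Exp Q_T .
\]
We have $c_j^{-2}\le1+6/L\le4$. By orthogonality and \eqref{eq:condinf},
\begin{gather}
\sum_T\Exp[w_T\mid\mathcal F]=\sum_j\Exp[|\chi_j|^2\mid\mathcal F]\le\Big(1+\frac6L\Big)\Exp[|\Phi|^2\mid\mathcal F]\le4,\label{eq:mass}\\
\sum_T(|T|-1)\,\Exp w_T=\sum_{i\ne j}\Exp|\Delta'_i\chi_j|^2\le4\mathcal I .\label{eq:degree}
\end{gather}

\emph{Step 3: bound each quadratic form.}
Since $|Y_j|\le1$, we always have $H_T\succeq-I$, and so $Q_T\ge-w_T$. By \eqref{eq:mass}, the event $\Bad$ contributes at least $-4\Prob(\Bad)$ to $Q$.

Outside $\Bad$, we have $H_T\succeq-\delta I$ for every $T\subset J$ with $|T|\le q+1$. For a larger $T\subset J$, average this inequality over all $(q+1)$-subsets of $T$. This gives $H_T\succeq-\delta\frac{|T|-1}qI$. Hence, for every nonempty $T\subset[n]$,
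\begin{equation}\label{eq:good}
Q_T\ge-\delta\Big(1+\frac{|T|-1}q\Big)w_T-2e_T,\qquad
e_T=\sum_{j\in T\setminus J}\ \sum_{i\in T\setminus\{j\}}|H_{ij}|\,|\phi_i^T|\,|\phi_j^T| .
\end{equation}
If $J=[n]$, then $e_T=0$, and the lemma follows from \eqref{eq:mass}--\eqref{eq:good}.

\emph{Step 4: columns of small leverage.}
Put $R=\ell^{-1/3}$. We use \eqref{eq:good} only when $|T|-1\le R$. For the remaining sets we use $Q_T\ge-w_T\ge-\frac{|T|-1}Rw_T$, and by \eqref{eq:degree} they contribute at least $-4\ell^{1/3}\mathcal I$.

For $j\in T\setminus J$ we have $\phi_j^T=u_j^\top\Phi'_{T\setminus\{j\}}+u_j^\top\Phi'_T$. The first summand does not depend on $Y_j$, and $\Exp_jH_{ij}^2=\ip{Y_i}{\Sigma_jY_i}\le\tau$. For the second summand we use $|u_j|^2\le\ell$ and $|H_{ij}|\le1$. Thus
\[
\Exp H_{ij}^2|\phi_j^T|^2\le2\tau\,\Exp|u_j^\top\Phi'_{T\setminus\{j\}}|^2+2\ell\,\Exp|\Phi'_T|^2 .
\]
Sum this over all $T$ with $|T|-1\le R$ and all pairs $i,j$ occurring in $e_T$. By \eqref{eq:condinf}, the sum is at most
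\[
2\tau\sum_V|V|\sum_j\Exp|u_j^\top\Phi'_V|^2+2\ell R\sum_T|T|\,\Exp|\Phi'_T|^2\le2(\tau+\ell R)\mathcal I .
\]
By \eqref{eq:degree}, the sum of $\Exp|\phi_i^T|^2$ over the same range is at most $4\mathcal I$. Cauchy--Schwarz now gives
\[
2\sum_{|T|-1\le R}\Exp e_T\le4\sqrt{2(\tau+\ell R)}\;\mathcal I\le6(\sqrt\tau+\ell^{1/3})\mathcal I .
\]
Adding the contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $\gamma=\sigma/a\in(0,1]$. By convexity of the squared norm,
\[
|A\Phi|^2\ge(1-\gamma)|A\Phi-W|^2-\frac{1-\gamma}\gamma|W|^2 .
\]
Together with \eqref{eq:energy} and Lemma~\ref{lem:skorokhod}, this gives
\[
\Exp\ip\Phi{X\Phi}\le\gamma\mu+(1-\gamma)(\tau\mu-Q)+\frac{1-\gamma}\gamma\Exp|W|^2 .
\]
Insert Lemmas~\ref{lem:mean} and~\ref{lem:cross}. The coefficient of $\mu$ is at most
\[
\gamma+(1-\gamma)\Big(\delta+\frac{\sigma^2}\gamma\Big)+\tau+\frac{6\delta}L=1-(a-\sigma)^2+\tau+\frac{6\delta}L\le\lambda .
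\]
Since $\tau/\gamma\le\tau/\sigma\le\sqrt\tau$ and $\delta\le\lambda$, the coefficient of $\mathcal I$ is at most $\xi$. This includes the case $U=I_n$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:subsets}}\label{sec:proofs}

In both proofs we may assume $\sigma\le a$ for the value of $\sigma$ specified below, as otherwise the event in question is empty. We apply Theorem~\ref{thm:general} with
\[
K=1,\qquad L=\lceil14/\varepsilon\rceil,\qquad\eta=\varepsilon/12,\qquad\lambda=1-(a-\sigma)^2+\varepsilon/2 .
\]
Then \eqref{eq:params} holds whenever $\tau\le1/L$. Since $\varepsilon/2\le\lambda\le3/2$, we have $(1+4\eta)\lambda\le1-(a-\sigma)^2+\varepsilon$. Therefore
\begin{equation}\label{eq:simple}
\Prob\big\{1-\lambda_{\max}(X)\le(a-\sigma)^2-\varepsilon\big\}\le\frac{384}{\varepsilon^2}\Prob(\Bad)+3r\,e^{-2\eta^2\lambda/\xi}.
\end{equation}
Note also that a family of unit vectors has $\smin<a$ exactly when its hollow Gram matrix has an eigenvalue below $-\delta$.

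\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y_j$ be the columns of $S^\top$. Then $\tau=1/k$, $\sigma^2=r/k$ and $\smin(S^\top U)^2=1-\lambda_{\max}(X)$. Put
\[
h=\log(3r^2),\qquad q=\lceil4h/\eta^2\rceil,\qquad\ell=\big(\eta^2\varepsilon/(40h)\big)^3 .
\]
For $r\ge C(\varepsilon)$ we have $\tau\le1/L$ and $\sqrt\tau\le\ell^{1/3}$. Hence $\xi\le2\eta^2\lambda/h$, and the last term of \eqref{eq:simple} is at most $1/r$. The event $\Bad$ involves at most $Lr/\ell\le Cr\log^3r$ independent copies of $Y$, and $q+1\le C\log r$. So $\Prob(\Bad)\le\pi_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subsets}]
Let $v_j$ be the columns of $M$, and let $\epsilon_j$ be independent symmetric signs. Take $U=I_n$ and $Y_j=\epsilon_j\mathbf 1_{\{j\in\Omega(p)\}}v_j$. Then $\tau=p$, $\sigma^2=p\|M\|^2$ and $\smin(M_{\Omega(p)})^2=1-\lambda_{\max}(X)$. Here $\xi=4\lambda/q$, so the last term of \eqref{eq:simple} equals $3ne^{-\varepsilon^2q/288}$.

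The indices $j$ for which some copy $Y_j^l$ is nonzero form a set distributed as $\Omega(p')$, with $p'\le Lp$. Zero vectors and signs do not affect the negative eigenvalues of a hollow Gram matrix. Thus on $\Bad$ this set contains a $(q+1,a)$-obstruction, and $\Prob(\Bad)\le\pi_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
All events involved are monotone in the chosen set, and $|\Omega(\theta k/n_k)|/k\to\theta$ in probability. As $\theta$ is quantified in every statement, we may replace the uniform subset by $\Omega(\theta k/n_k)$. A matrix containing a $(q_k,a)$-obstruction has $\smin<a$, which gives one implication in each part.

For the converses, fix $a\in(0,1]$ and take $\varepsilon=a^2/8$. For every sufficiently small $\theta'>0$, the density $p=\theta'k/n_k$ satisfies $p\le1/L$ and $\sqrt p\,\|M^{(k)}\|\le a/2$. Theorem~\ref{thm:subsets} gives
\[
\Prob\big\{\smin(M^{(k)}_{\Omega(p)})^2\le a^2/8\big\}\le C(a)\,\Prob\{\Omega(Lp)\text{ contains a $(q_k,a)$-obstruction}\}+o(1).
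\]
Taking $L\theta'\le\theta$ proves (1). In (2) the left side tends to $1$, so $\Omega(Lp)$ contains an obstruction with probability at least $1/C(a)-o(1)$. If $mL\theta'\le\theta$, then $\Omega(\theta k/n_k)$ can be coupled to contain $m$ independent copies of $\Omega(Lp)$. Since $m$ is arbitrary, (2) follows.
\end{proof}

\begin{remark}[Logarithmic size is needed]\label{rem:simplex}
Fix a small $p$. Let the $n$ columns of $M$ be the vertices of mutually orthogonal regular simplices, each with $m+1$ vertices, where $m\sim\log n/(2\log(1/p))$. Then $\|M\|^2\le2$, and every set $T$ satisfies $\smin(M_T)^2\ge1-|T|/m$. So all sets of size $o(\log n)$ are nearly orthonormal. Yet with probability $1-o(1)$ the set $\Omega(p)$ contains a whole simplex, and then $\smin(M_{\Omega(p)})=0$.
\end{remark}

\section{Sparse sketches and OSI}\label{sec:sparse}

In both models of Definition~\ref{def:sparse}, the columns of $S^\top$ are i.i.d.\ centered unit vectors with covariance $I_k/k$. The \emph{support graph} of a set $T$ of columns joins each column in $T$ to the rows where it is nonzero. Rows that meet no column of $T$ are omitted.

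\subsection{Small sets of columns}

\begin{lemma}[Near-forests are well invertible]\label{lem:forest}
Let $T$ be a set of $m$ columns, each with $\zeta$ nonzero entries $\pm\zeta^{-1/2}$. Suppose that their support graph becomes a forest after at most $g$ edges are deleted. Then $\zeta H_T\succeq-(1+2\sqrt m+g)I$.
\end{lemma}

\begin{proof}
Let $\epsilon_{hj}$ be the signs of the entries. For a unit vector $x\in\R^T$,
\[
\zeta\ip x{H_Tx}=\sum_{\text{rows }h}\Big[\Big(\sum_{j\sim h}\epsilon_{hj}x_j\Big)^2-\sum_{j\sim h}x_j^2\Big].
\]
Each bracket is at least $-1$. Discard the at most $g$ rows that meet a deleted edge, and root each component of the remaining forest at a column. A row with parent $j$ and set of children $\mathcal C$ contributes at least
\[
-2|x_j|\sum_{c\in\mathcal C}|x_c|-\sum_{c\in\mathcal C}x_c^2 .
\]
Each column $c$ is a child of at most one row; let $j(c)$ be the parent of that row. The remaining rows contribute at least $-1-2\sum_c|x_{j(c)}||x_c|\ge-1-2\sqrt m$.
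\end{proof}

\begin{lemma}[Sparse sketches have no small obstructions]\label{lem:noobs}
For $B\ge1$ there is $C_1=C_1(B)\ge1$ with the following property. Let $k\ge r\ge C_1$ and $1\le s\le B\log r$. Take $N\le2re^{4\sqrt{\log r}}$ independent columns from either model. With probability at least $1-r^{-3}$, every set $T$ of at most $s$ of them satisfies $H_T\succeq-(C_1\sqrt s/\zeta_*)I$.
\end{lemma}

\begin{proof}
Suppose first that $\zeta>e^{3\sqrt{\log r}}$. Given the supports, $\zeta H_{ij}$ is a sum of at most $\zeta$ independent signs. By Hoeffding's inequality,
\[
\Prob\{|H_{ij}|>1/(s\zeta_*)\}\le2\exp\big(-e^{\sqrt{\log r}}/(2s^2)\big).
\]
For large $r$, a union bound over pairs gives $\|H_T\|\le1/\zeta_*$ for all $|T|\le s$, with the required probability.

Now let $\zeta\le e^{3\sqrt{\log r}}$, and put $g=\lceil22s/\sqrt{\log r}\,\rceil+8\le22\sqrt{Bs}+9$. Fix a set $T$ of $m\le s$ columns, and reveal their $m\zeta$ nonzero positions one by one. Call a position a \emph{hit} if its row is already occupied. In both models, each position is a hit with conditional probability at most $2m\zeta/k$. So the probability that some set of size $m$ has at least $m+g$ hits is at most
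\[
\binom Nm\binom{m\zeta}{m+g}\Big(\frac{2m\zeta}k\Big)^{m+g}
\le\Big(\frac{2e^2N\zeta^2}k\Big)^m\Big(\frac{2em\zeta^2}k\Big)^g
\le e^{11s\sqrt{\log r}}\,r^{-g/2}\le r^{-4}.
\]
Summing over $m\le s$, we see that with probability at least $1-r^{-3}$ every $T$ with $|T|\le s$ has fewer than $|T|+g$ hits.

The matrix $H_T$ is block diagonal over the components of the support graph, so we may assume that this graph is connected. If $|T|=m$ and there are $w$ hits, the graph has $m\zeta$ edges and $m+m\zeta-w$ vertices. Deleting $w-m+1\le g$ edges therefore leaves a spanning tree. Lemma~\ref{lem:forest} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Here $\tau=1/k$ and $\sigma^2=r/k$. We assume throughout that $r$ is large in terms of $\varepsilon$. Put
\[
L=2,\qquad\eta=\frac\varepsilon{16},\qquad h=\log\frac{6r}{K\beta},\qquad q=\Big\lceil\frac{4h}{\eta^2}\Big\rceil,\qquad\ell=\Big(\frac{\eta^2}{20h\zeta_*}\Big)^3 .
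\]
Then $h\le3\log r$, so $q+1\le B\log r$ with $B=B(\varepsilon)$. Also $|J|\le r/\ell\le re^{4\sqrt{\log r}}$. Put $\delta=C_1(B)\sqrt{q+1}/\zeta_*$. Since $r/(K\beta)\ge2$, it suffices to prove that, with probability at least $1-\beta$,
\begin{equation}\label{eq:goal}
s_{(K)}(S^\top U)^2\ge(1-\sigma)^2-\varepsilon\sigma-12\delta .
\end{equation}
If $\delta>1-\sigma^2$, the right side is negative. Otherwise $a=\sqrt{1-\delta}\ge\sigma$, and Lemma~\ref{lem:noobs} gives $\Prob(\Bad)\le r^{-3}$.

Since $(a-\sigma)^2\ge(1-\sigma)^2-\delta$, condition \eqref{eq:params} holds with
\[
\lambda=1-(1-\sigma)^2+\tau+4\delta\ \ge\ \max(\sigma,1/\zeta_*).
\]
The three terms of $\xi$ satisfy
\[
\frac{4\lambda}q\le\frac{\eta^2\lambda}h,\qquad
10\sqrt\tau=\frac{10\sigma}{\sqrt r}\le\frac{\eta^2\lambda}{2h},\qquad
10\ell^{1/3}\le\frac{\eta^2\lambda}{2h}.
\]
So the probability in Theorem~\ref{thm:general} is at most $16\zeta_*/(\eta r^3)+3re^{-h}/K\le\beta$. Outside that event, $s_{(K)}(S^\top U)^2\ge1-(1+4\eta)\lambda$. Finally,
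\[
(1+4\eta)\lambda\le1-(1-\sigma)^2+8\eta\sigma+3\tau+12\delta ,
\]
and $8\eta\sigma+3\tau\le\varepsilon\sigma$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Matching upper bounds on the injectivity}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
We use the test vector of \cite{HRT}. The matrix $A=S^\top U$ has $r$ i.i.d.\ columns. Let $\Pi$ be the spectral projection of $A^\top A$ onto $[0,\alpha]$. Put $B=\lceil8/\alpha\rceil$ and $m=B\zeta$. By increasing $C$, we may assume that $r$ is large.

Condition on the first column, and call its $\zeta$ nonzero rows the \emph{root rows}. Let $\mathcal E$ be the event that each root row is met by exactly $m$ other columns, and that no other column meets two root rows. A given column meets one prescribed root row and no other with probability at least $\zeta/(2k)$. It avoids all root rows with probability at least $1-\zeta^2/k$. Hence
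\[
\Prob(\mathcal E)\ge\frac{(r/2)^{m\zeta}}{(m!)^\zeta}\Big(\frac\zeta{2k}\Big)^{m\zeta}\Big(1-\frac{\zeta^2}k\Big)^r
\ge(4BD)^{-B\zeta^2}e^{-2\zeta^2}.
\]

On $\mathcal E$, let $x_1=1$. Give each column that meets a root row the coefficient $\pm1/m$, with the sign chosen so that $Ax$ vanishes on the root rows, and set the other coefficients to zero. Then $|x|^2\le2$. The signs outside the root rows are still independent, so $\Exp[|Ax|^2\mid\mathcal E]\le m\zeta/m^2=1/B$. With conditional probability at least $1/2$ we thus have $|Ax|^2\le\alpha/4$, and then $|(I-\Pi)x|\le1/2$. In that case
\[
1=\ip{e_1}x\le\sqrt2\,|\Pi e_1|+\tfrac12,
\]
so $\Pi_{11}\ge1/8$. By symmetry, $\Exp\tr\Pi\ge re^{-C_0\zeta^2}$ for some $C_0=C_0(D,\alpha)\ge1$.

By Cauchy interlacing, replacing one column changes $\tr\Pi$ by at most one. The Efron--Stein inequality gives $\operatorname{Var}(\tr\Pi)\le r$. If $C\ge4C_0$, then $\Exp\tr\Pi\ge r^{3/4}$. By Chebyshev's inequality, $\tr\Pi\ge\frac12\Exp\tr\Pi\ge re^{-C\zeta^2}$ with probability at least $1-4/\sqrt r$.
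\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
The second case follows from Proposition~\ref{prop:sharp}. In the first case, Theorem~\ref{thm:sparse} with $K=1$ and $\beta=1/r$ gives $\liminf\alpha_r(S)\ge(1-\sqrt y)^2$.

For the reverse inequality, take a coordinate subspace. Then $A=S^\top U$ has i.i.d.\ columns distributed as a vector $Y$ with covariance $I_k/k$. We use the theorem of Bai and Zhou \cite[Theorem~1.1]{BZ}: if $\operatorname{Var}(Y^\top FY)\to0$ for all deterministic matrices $F$ of bounded norm, then the empirical spectral distribution of $A^\top A$ converges to the Marchenko--Pastur law with ratio $y$. It is enough to check this for real symmetric $F$.

The diagonal part of $Y^\top FY$ is an average of $\zeta$ diagonal entries of $F$, sampled independently or without replacement. Its variance is at most $\|F\|^2/\zeta$. Two given coordinates both lie in the support with probability at most $(\zeta/k)^2$, so the off-diagonal part has variance at most $2|F|^2/k^2\le2\|F\|^2/k$. Both bounds tend to zero. The support of the limiting law begins at $(1-\sqrt y)^2$, so $\limsup\alpha_r(S)\le(1-\sqrt y)^2$.
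\end{proof}

\section{Open Problems}\label{sec:open}

Corollary~\ref{cor:limit} leaves a window of constant width on the scale $\sqrt{\log r}$.

\begin{problem}[The critical window]
Find the limit of $\alpha_r(S)$ when $r/k\to y$ and $\zeta/\sqrt{\log r}\to c\in(0,\infty)$. Is it exactly $(1-\sqrt y)^2$ for all $c$ above a finite threshold?
\end{problem}

Theorem~\ref{thm:main} looks for obstructions among more rows than a coordinate subspace uses. This costs nothing for sparse sketches, but it could matter for other distributions.

\begin{problem}[Coordinate subspaces as the worst case]
Can the sample size $Cr\log^3r$ in Theorem~\ref{thm:main} be replaced by $Cr$?
\end{problem}

A positive answer would show that, up to constants, a sketch of the kind considered there is an OSI exactly when it injects coordinate subspaces.

\end{document}
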